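\documentclass[runningheads,envcountsame]{llncs}
\usepackage{amsmath,amssymb,stmaryrd}
\usepackage[shortlabels]{enumitem}

\newcommand{\R}{\mathcal{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ta}{\mathsf{a}}
\newcommand{\tb}{\mathsf{b}}
\newcommand{\tc}{\mathsf{c}}
\newcommand{\nf}{\operatorname{nf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wt}[1]{\lVert #1\rVert}
\newcommand{\enc}[1]{\llbracket #1\rrbracket}
\newcommand{\lm}{{\triangleleft}}
\newcommand{\bl}{{\square}}
\newcommand{\lend}{{\vdash}}
\newcommand{\rend}{{\dashv}}
\newcommand{\toC}{\to_{\mathrm{C}}}
\newenvironment{proofof}[1]
  {\par\medskip\noindent\textit{Proof of #1.}\ }{\qed\par\medskip}

\title{Two Equations Suffice: The Word Problem and Relative Termination
for Two-Relation Monoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Two Equations Suffice}
\institute{}

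\begin{document}
\maketitle

\begin{abstract}
Dependency pairs have recently been extended to \emph{relative termination}
with arbitrary non-duplicating base rules. This includes termination modulo
equations between strings. We show that this setting reaches its full
difficulty with two equations: every finite set of string equations can be
simulated by $\ta\tb^8=\tb^4$ and one further equation over $\{\ta,\tb\}$.
In particular, there is a monoid with two generators and \emph{two defining
relations} whose \emph{word problem is undecidable}. The best previous bound,
due to Matiyasevich in 1967, was three relations. We also obtain two fixed
equations modulo which termination of a single string rewrite rule is
$\Pi^1_1$-complete. So even for this one base system, relative termination
cannot be reduced to ordinary termination or to dependency pair problems with
minimal chains.
\end{abstract}

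\section{Introduction}\label{sec:intro}

Many termination problems involve rules that are not expected to terminate
themselves. A rewrite system $\R$ terminates \emph{relative} to a system $\R^=$
if every derivation with $\R\cup\R^=$ has only finitely many $\R$-steps
\cite{Geser}. The classical instance is termination \emph{modulo} a set $E$ of
equations, where $\R^=$ contains both orientations of each equation.

For ordinary termination, the method of choice is \emph{dependency pairs (DPs)}
\cite{ArtsGiesl}, and Problem \#106 of the RTA list \cite{RTA106} calls for a
relative counterpart. The published counterparts restrict $\R^=$ in different
ways. The equational DPs of Giesl and Kapur \cite{GieslKapur} need an
algorithm for finitary $E$-unification. Iborra, Nishida, Vidal, and Yamada
\cite{Iborra} assume that $\R^=$ neither duplicates variables nor creates
defined symbols of $\R$. The annotated DPs of Kassing, Vartanyan, and Giesl
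\cite{KVG} only exclude duplication, so they cover all finite sets of equations
between non-empty strings. In general, however, the last two approaches lose
\emph{minimal} chains, on which usable rules and the subterm criterion rest.
Since the theories of interest usually have very few equations, one would like
to know how small $E$ must be to guarantee better behavior.

For the most basic problem about $E$, the \emph{word problem}, this question
has a long history. Markov \cite{Markov} and Post \cite{Post} found finite sets
of string equations with undecidable word problem in 1947. Tseitin
\cite{Tseitin} gave an example with seven equations, and in 1967 Matiyasevich
\cite{Mat67} gave one with three. To the best of our knowledge, the cases of
one and of two equations have been open since then; see \cite{NB} for a survey.

In this paper, we settle the case of two equations. We simulate an arbitrary
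finite set of string equations by
\[
  E=\{\,\ta\tb^8=\tb^4,\;\; L=M\,\}
\]
for explicit words $L,M\in\{\ta,\tb\}^*$ (Thm.~\ref{thm:sim}). Hence, there is
a two-relation monoid with undecidable word problem (Cor.~\ref{cor:wp}). Our
analysis covers all words, not just the encodings of inputs, and thus it also
applies to termination. For a fixed choice of $L$ and $M$, termination of a
single rule modulo $E$ is $\Pi^1_1$-complete (Thm.~\ref{thm:pi11}). It is
therefore exactly as hard as relative termination of arbitrary term rewrite
systems (TRSs).

\medskip\noindent
\textbf{Structure:} Sect.~\ref{sec:prelim} fixes our notation, and
Sect.~\ref{sec:known} recalls the earlier results on DPs and on small theories
that we build on. Sect.~\ref{sec:two} presents the two equations and the
simulation theorem. Sect.~\ref{sec:term} derives the consequences for relative
termination, and Sect.~\ref{sec:concl} discusses what remains open. The proofs
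are collected in App.~\ref{app}.

\section{Relative String Rewriting}\label{sec:prelim}

We follow the terminology of \cite{BookOtto}. A \emph{string rewrite system
(SRS)} $\R$ is a finite set of rules $\ell\to r$ between words, and
$x\ell y\to_\R xry$ holds for all words $x,y$. An occurrence of a left-hand
side is a \emph{redex}, and a word without redexes is \emph{irreducible}. An
SRS is \emph{convergent} if it is terminating and confluent. Then every word
reduces to a unique irreducible word, its \emph{normal form}. A terminating
SRS is confluent iff all its critical pairs are joinable.

For a finite set $E$ of equations over an alphabet $\Gamma$, let $=_E$ be the
congruence on $\Gamma^*$ generated by $E$. The quotient is the monoid with the
generators $\Gamma$ and the defining relations $E$. Its \emph{word problem} is
to decide for given $u,v\in\Gamma^*$ whether $u=_Ev$.

As in \cite{KVG}, we say that $\R/\R^=$ is \emph{SN} if $\R$ terminates
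relative to $\R^=$, and we call $\R^=$ the \emph{base} system. We write $\R/E$
if the base system consists of both orientations of the equations in $E$.

\begin{example}[Redex-Creating Equations]\label{ex:create}
The SRS $\R=\{\ta\to\tb\}$ terminates modulo $\ta\tb=\tb\ta$, since this
equation preserves the number of $\ta$'s. It does not terminate modulo
$E=\{\ta\tb^8=\tb^4\}$, because $\tb^4=_E\ta\tb^8\to_\R\tb^9$ and $\tb^9$
contains $\tb^4$ again.
\end{example}

\section{Dependency Pairs and Small Theories}\label{sec:known}

Sect.~\ref{sec:dp} states two results on DPs that are only needed in
Sect.~\ref{sec:term}. Sect.~\ref{sec:few} describes the closest earlier work on
the word problem.

\subsection{Dependency Pairs and Minimal Chains}\label{sec:dp}

We regard a word as a term over unary symbols whose root is the first letter.
A letter is \emph{defined} in $\R$ if it is the first letter of a left-hand
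side. The set $\mathcal{DP}(\R)$ contains $\ell^\#\to t^\#$ for each rule
$\ell\to r$ and each suffix $t$ of $r$ that begins with a defined letter, where
$\#$ marks the first letter. A \emph{DP problem} $(\mathcal P,\mathcal Q)$ is SN
if it has no infinite \emph{chain}, i.e., no derivation consisting of
$\mathcal Q$-steps and infinitely many $\mathcal P$-steps at the root. A chain
is \emph{minimal} if all its terms terminate w.r.t.\ $\mathcal Q$.

\begin{theorem}[Dominance \cite{Iborra}, for Strings]\label{thm:iborra}
If no defined letter of $\R$ occurs in a right-hand side of $\R^=$, then
$\R/\R^=$ is SN iff $(\mathcal{DP}(\R),\R\cup\R^=)$ is SN.
\end{theorem}

One may restrict attention to techniques for minimal chains if every term has
only finitely many $\R^=$-reducts \cite{Iborra}. Without such a condition,
minimality changes the degree of undecidability.

\begin{theorem}[Degrees of Undecidability \cite{EGZ}]\label{thm:egz}
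Termination of TRSs and the absence of infinite minimal chains are
$\Pi^0_2$-complete. The absence of arbitrary infinite chains is
$\Pi^1_1$-complete.
\end{theorem}

Thm.~\ref{thm:egz} places no bound on the number of rules. We will reach
$\Pi^1_1$-completeness with a single rule and two fixed equations.

\subsection{Theories with Few Equations}\label{sec:few}

Matiyasevich \cite{Mat67} stores many equations in one long equation $L=M$.
Two further short equations make it possible to select any of the stored
equations by placing $L$ and $M$ in a suitable context. For directed rules,
Matiyasevich and S\'enizergues \cite{MS} showed that accessibility and
termination are undecidable for three rules.

We take the idea of a long equation from \cite{Mat67}, and we also use two
auxiliary equations for the selection. Our selection mechanism is different,
however. It is designed so that the second auxiliary equation can itself be
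stored in $L=M$ and recovered by the first one alone.

\section{Packing Many Equations into Two}\label{sec:two}

The words $L$ and $M$ will consist of consecutive blocks, one for each stored
equation. To select a block, we have to erase everything on its right and on
its left. Sect.~\ref{sec:carry} and \ref{sec:transport} provide these two
operations. Sect.~\ref{sec:long} defines $L$ and $M$, and Sect.~\ref{sec:sim}
shows that they have no harmful consequences.

\subsection{Digits and Carries}\label{sec:carry}

\begin{definition}[Digits and Weights]
For an integer $d\geq-4$, the \emph{digit} $[d]$ is the word $\ta\tb^{4+d}$.
Every $w\in\{\ta,\tb\}^*$ has a unique factorization
$w=\tb^k[d_1]\cdots[d_n]$, and we call $[d_1],\ldots,[d_n]$ \emph{the digits
of $w$}. The word $w$ is \emph{proper} if $k=0$, i.e., if it is empty or begins
with $\ta$. Its \emph{weight} is $\wt w=k+d_1+\dots+d_n$.
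\end{definition}

So the weight is additive, with $\wt\ta=-4$ and $\wt\tb=1$. Appending $\tb$
increments the last digit: $[d]\,\tb=[d+1]$. We orient our first equation as
the \emph{carry rule}
\begin{equation}\tag{C}\label{eq:C}
  \ta\tb^8\;\to\;\tb^4 .
\end{equation}
It turns a digit $[d]$ with $d\geq4$ into $\tb^d$, which is thereby added to the
preceding digit. In other words, $\ta\tb^{k+4}\toC\tb^k$ for all $k\geq4$.

\begin{lemma}[Carries]\label{lem:carry}
Let $w$ be a product of non-negative digits. Then
$w\,\tb^k\toC^*\tb^{\wt w+k}$ for all $k\geq4$. If the last digit of $w$ is
$[3]$, then this holds for all $k\geq1$.
\end{lemma}

\begin{example}
We have $[2][0][3]\,\tb=[2][0][4]\toC[2][4]\toC[6]\toC\tb^6$. So a single $\tb$
erases everything about this word except its weight. A negative digit can stop
the carry, as in $[1][-4][2][3]\,\tb\toC^*[1][2]$.
\end{example}

\subsection{The Transport Rule}\label{sec:transport}

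If the blocks are separated by negative digits, then multiplying with a power
of $\tb$ erases any desired number of blocks from the right. But a carry cannot
reach the left of a block without destroying the block. So we need a second
kind of signal, which crosses a block and sets off a carry only afterwards.

\begin{definition}[Transport Rule]
For a parameter $N\geq2$, let
\[
  \alpha=[1][3],\qquad \tau=[0][3],\qquad H=[2]^N .
\]
The SRS $\A$ consists of \eqref{eq:C} and the \emph{transport rule}
\begin{equation}\tag{T}\label{eq:T}
  \alpha\,H\;\to\;H\,\tb\,\tau .
\end{equation}
\end{definition}

Both sides of \eqref{eq:T} are products of non-negative digits of weight
$2N+4$, as $H\tb\tau=[2]^{N-1}[3][0][3]$.

\begin{lemma}[Normal Forms]\label{lem:nf}
\begin{enumerate}[(a)]
\item $\A$ is convergent. We denote the normal form of $w$ by $\nf(w)$.
\item If $z$ is proper and irreducible and its first digit is at most $1$, then
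  $\nf(xz)=\nf(x)\,z$ for all $x\in\{\ta,\tb\}^*$.
\end{enumerate}
\end{lemma}

We think of $H$ as a head that moves to the left. It crosses $[2]$ without any
rewrite step, since $[2]H$ and $H[2]$ are the same word. It crosses $\alpha$
by \eqref{eq:T} and leaves $\tb\tau$ behind. If it crosses two \emph{adjacent}
copies of $\alpha$, then it leaves $\tb\tau\tb\tau=\tb\,[0][4]\,\tau$, and the
digit $[4]$ starts a carry. Therefore, $\alpha\alpha$ will mark the left end of
a block, whereas the copies of $\alpha$ inside a block are separated by $[2]$'s.

\begin{definition}[Codes]\label{def:codes}
For an alphabet $\Delta=\{c_1,\ldots,c_m\}$, let $\mu=m+3$ and define the
morphisms $f,g:\Delta^*\to\{\ta,\tb\}^*$ by
\[
  f(c_i)=[2]^i\,\alpha\,[2]^{2m+2-i}\,\alpha,\qquad
  g(c_i)=[2]^i\,\tb\tau\,[2]^{2m+2-i}\,\tb\tau .
\]
\end{definition}

The code $f$ is used for storing equations and $g$ for applying them. We have
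$\wt{f(u)}=\wt{g(u)}=4\mu|u|$, and $g(u)$ only has the digits $[0]$, $[2]$, and
$[3]$.

\begin{lemma}[Crossing a Block]\label{lem:cross}
For all $u\in\Delta^*$, we have
$\alpha\alpha\,f(u)\,H\to_\A^*\tb^{2N+5}\,\tau\,g(u)$.
\end{lemma}

If $N$ is large, then the carry $\tb^{2N+5}$ erases all remaining blocks on
the left.

\subsection{The Long Equation}\label{sec:long}

From now on, let $E_0$ be an arbitrary finite set of equations over an alphabet
$\Gamma$, where we discard equations with identical sides. Since $\A$ preserves
weights, we first apply the standard device of padding with a blank.

\begin{definition}[Padded Equations]\label{def:pad}
Let $\Delta=\Gamma\uplus\{\bl,\lm\}$. The \emph{padded equations}
$u_1=v_1,\ldots,u_r=v_r$ are
\begin{itemize}
\item the equations of $E_0$, where the shorter side is extended by $\bl$'s to
  the length of the longer one,
\item $c\,\bl=\bl\,c$ for all $c\in\Gamma$, and
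\item $\lm=\lm\,\bl$.
\end{itemize}
\end{definition}

Only the last of these equations changes the length, and it is the only one
that contains $\lm$. For a word $w$ that ends with $\tb^4$, let $w^-$ be $w$
without this suffix.

\begin{definition}[The Two Equations]\label{def:E}
For $u\in\Delta^+$, let
\[
  s(u)=\mu|u|+2\qquad\text{and}\qquad
  S(u)=\ta^{s(u)}\,\bigl(\alpha\alpha\,f(u)\bigr)^- .
\]
We fix $N=2(s_{\max}+r)$, where $s_{\max}$ is the maximum of all $s(u_k)$ and
$s(v_k)$. For $0\leq k\leq r$, let
\[
  P_k=(\alpha H)^-\,S(u_1)\cdots S(u_k),\qquad
  Q_k=(H\tb\tau)^-\,S(v_1)\cdots S(v_k).
\]
Finally, let $L=P_r\,\ta$, $M=Q_r\,\ta$, and $E=\{\ta\tb^8=\tb^4,\;L=M\}$.
\end{definition}

The set $E$ can be computed from $E_0$ in polynomial time. In the following,
let $K_k(u)=4\,(N-k-\mu|u|)+1$.

\begin{lemma}[Selection]\label{lem:select}
\begin{enumerate}[(a)]
\item For $u\in\Delta^+$ and $j\geq5$, we have $S(u)\,\tb^j\toC^*\ta\tb^j$.
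\item For $0\leq k\leq r$, we have
  $L\,\tb^{8+4(r-k)}\toC^*P_k\tb^4$ and $M\,\tb^{8+4(r-k)}\toC^*Q_k\tb^4$.
\item For $1\leq k\leq r$, we have
  \[
    P_k\tb^4H\to_\A^*\tb^{K_k(u_k)}\,\tau g(u_k)\qquad\text{and}\qquad
    Q_k\tb^4H\to_\A^*\tb^{K_k(v_k)}\,\tau g(v_k).
  \]
\end{enumerate}
\end{lemma}

Part (b) only uses the carry rule. For $k=0$ it yields $\alpha H=_EH\tb\tau$.
So \emph{the transport rule is a consequence of $E$}, and hence (c) also
describes equalities modulo $E$. This is the step that saves the third
equation.

\begin{example}
Let $\Gamma=\{\tc\}$ and $E_0=\{\tc\tc=\tc\}$. The padded equations are
$\tc\tc=\tc\bl$, $\tc\bl=\bl\tc$, and $\lm=\lm\bl$. So $m=r=3$, $\mu=6$,
$s_{\max}=14$, and $N=34$. Multiplying $L=M$ by $\tb^{20}$ on the right gives
\eqref{eq:T}. Multiplying by $\tb^{16}H$ instead gives
$\tb^{85}\tau g(\tc\tc)=_E\tb^{85}\tau g(\tc\bl)$. If we now multiply by
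$\ta^{21}\tb^3$ on the left, then we obtain
\[
  \tb^4\,\tau g(\tc\tc)\;=_E\;\tb^4\,\tau g(\tc\bl).
\]
This equation can be applied after any encoded letter, because $g(c)$ ends with
$\tb^4\tau$ for every $c\in\Delta$.
\end{example}

\subsection{The Simulation Theorem}\label{sec:sim}

It remains to show that $E$ does not identify too much. The equation
$\ta\tb^8=\tb^4$ can create long factors when it is applied from right to left,
so we have to consider $L=M$ in \emph{every} context. The next lemma shows that
a right context has only three possible effects. It makes the two sides equal,
or it gets stuck at a digit that does not occur in $g$-codes, or it selects one
of the stored equations. We write $w\approx w'$ for $\nf(w)=\nf(w')$.

\begin{lemma}[Right Contexts]\label{lem:contexts}
For every $y\in\{\ta,\tb\}^*$, one of the following holds.
\begin{enumerate}[(i)]
\item $Ly\approx My$.
\item $Ly\approx p\,[d]\,z$ and $My\approx p'\,[d']\,z$ for some words $p,p'$,
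  some $d,d'\in\{-2,-1,1\}$, and a proper word $z$ such that $[d]z$ and $[d']z$
  are irreducible.
\item $Ly\approx\tb^{K_k(u_k)}\,\tau g(u_k)\,z$ and
  $My\approx\tb^{K_k(v_k)}\,\tau g(v_k)\,z$ for some $1\leq k\leq r$ and a
  proper irreducible word $z$.
\end{enumerate}
\end{lemma}

This suggests decoding a word from the right for as long as possible and
ignoring the rest.

\begin{definition}[Trace and Reading]\label{def:read}
Let $w\in\{\ta,\tb\}^*$, and consider the longest suffix of $\nf(w)$ of the form
\begin{equation}\label{eq:form}
  \tau\;[2]^{j_1}\tb\tau\;\cdots\;[2]^{j_n}\tb\tau
  \qquad\text{with $n\geq0$ and $j_1,\ldots,j_n\geq1$.}
\end{equation}
The \emph{trace} of $w$ is the sequence $(j_1,\ldots,j_n)$, or the empty
sequence if there is no such suffix. Let $\tr(c_i)=(i,\,2m+2-i)$, and extend
$\tr$ to $\Delta^*$ by concatenation.

To \emph{read} $w$, we repeatedly remove a suffix $\tr(c)$ with $c\in\Delta$
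from its trace. We stop if this is impossible or if we have just removed
$\tr(\lm)$. The \emph{reading} $\rho(w)\in\Delta^*$ consists of the removed
letters from left to right, and $\rho_0(w)\in\Gamma^*$ results from $\rho(w)$ by
deleting $\bl$ and $\lm$.
\end{definition}

The numbers $j_1,\ldots,j_n$ are determined by the positions of the digit $[0]$
in \eqref{eq:form}. The first number of $\tr(c)$ is always at most $m$, and the
second one is greater than $m$.

\begin{lemma}[Invariance]\label{lem:inv}
For all $w,w'\in\{\ta,\tb\}^*$, $w=_Ew'$ implies
$\rho_0(w)=_{E_0}\rho_0(w')$.
\end{lemma}

We encode a word $w\in(\Gamma\cup\{\bl\})^*$ as
\[
  \enc w\;=\;\ta^{\mu|w|}\,\tb^4\,\tau\,g(\lm\,w).
\]
The leading $\ta$'s ensure that all encodings have the same weight. Now we can
state our main result.

\begin{theorem}[Simulation by Two Equations]\label{thm:sim}
Let $E_0$ be a finite set of equations over $\Gamma$, and let
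$E=\{\ta\tb^8=\tb^4,\;L=M\}$ be as in Def.~\ref{def:E}. Then for all
$u,v\in\Gamma^*$, we have $u=_{E_0}v$ iff $\enc u=_E\enc v$.
\end{theorem}

By choosing $E_0$ with undecidable word problem \cite{Markov,Post}, we obtain
the following corollary.

\begin{corollary}[Two-Relation Monoids]\label{cor:wp}
There are words $L,M\in\{\ta,\tb\}^*$ such that the monoid
$\langle\,\ta,\tb\mid\ta\tb^8=\tb^4,\;L=M\,\rangle$ has an undecidable word
problem.
\end{corollary}

For this theory, $E$-unification with a free constant is undecidable already on
ground terms. So there cannot be a unification algorithm as required in
\cite{GieslKapur}.

\section{Termination Modulo Two Equations}\label{sec:term}

In Sect.~\ref{sec:transfer} we transfer termination problems from $E_0$ to $E$,
and in Sect.~\ref{sec:degree} we determine their degree of undecidability.

\subsection{Transferring Rules}\label{sec:transfer}

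To keep $E$ from creating redexes as in Ex.~\ref{ex:create}, we anchor the rule
at a third letter $\$$. Termination refers to all start words, most of which
are not encodings. Here we benefit from the fact that Lemma~\ref{lem:inv} holds
for arbitrary words.

\begin{theorem}[Transfer of Termination]\label{thm:transfer}
Let $E_0$ and $E$ be as in Thm.~\ref{thm:sim}, let $u,v\in\Gamma^+$ with
$|u|=|v|$, and let $\R=\{\tau g(u)\,\$\to\tau g(v)\,\$\}$. Then $\R/E$ is SN iff
there are no words $z_1,z_2,\ldots\in\Gamma^*$ with $z_i\,v=_{E_0}z_{i+1}\,u$
for all $i\geq1$.
\end{theorem}

\subsection{The Degree of Undecidability}\label{sec:degree}

We apply Thm.~\ref{thm:transfer} to the equations of a Turing machine that
computes the parent of a node in a computable tree. When these equations are
used backwards, they choose an arbitrary child. The single rule specifies the
tree and is applied once per level.

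\begin{theorem}[One Rule Modulo Two Equations]\label{thm:pi11}
There is a fixed set $E=\{\ta\tb^8=\tb^4,\;L=M\}$ of equations over
$\{\ta,\tb\}$ such that the following problem is $\Pi^1_1$-complete: given a
rule $\ell\to r$ over $\{\ta,\tb,\$\}$, is $\{\ell\to r\}/E$ SN?
\end{theorem}

Relative termination of TRSs is in $\Pi^1_1$. So every relative termination
problem, even with a duplicating base TRS, can be transformed effectively into
an equivalent problem for one string rule modulo these two equations.
Thm.~\ref{thm:pi11} also limits what a DP framework can achieve.

\begin{corollary}[Loss of Minimality]\label{cor:dp}
Let $E$ be as in Thm.~\ref{thm:pi11}.
\begin{enumerate}[(a)]
\item No computable function maps each rule $\ell\to r$ to a TRS that
  terminates iff $\{\ell\to r\}/E$ is SN. The same holds for DP problems and
  the absence of infinite minimal chains.
\item SN is $\Pi^1_1$-complete for DP problems over unary symbols with one pair
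  and five rules.
\end{enumerate}
\end{corollary}

\section{Conclusion}\label{sec:concl}

We showed that two string equations can simulate any finite number of them.
This lowers the number of defining relations needed for an undecidable word
problem from three to two. It also shows that termination of a single rule
modulo two equations is already as hard as relative termination in general.
The hard instances are non-duplicating, and after reversal they satisfy the
dominance condition of Thm.~\ref{thm:iborra}. So the criteria of
\cite{Iborra,KVG} apply to them, and by Cor.~\ref{cor:dp} no effective, sound,
and complete refinement of these criteria can end in DP problems with minimal
chains.

Our construction does not address theories with a single equation. For the word
problem of monoids, this is now the only remaining number of relations. Nor
does it address two-relator groups, since it relies on the failure of
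cancellation: in a group, $\ta\tb^8=\tb^4$ forces $\ta=\tb^{-4}$.

\appendix
\section{Appendix}\label{app}

This appendix contains the proofs for Sect.~\ref{sec:two} and \ref{sec:term},
in the order of the statements.

\begin{proofof}{Lemma~\ref{lem:carry} (Carries)}
For $d\geq0$ and $k\geq4$, we have $[d]\,\tb^k=\ta\tb^{d+k+4}\toC\tb^{d+k}$, and
$d+k\geq4$. So the first claim follows by induction on the number of digits. If
$w=w'[3]$ and $k\geq1$, then $w\tb^k\toC w'\tb^{3+k}$ with $3+k\geq4$, and the
first claim applies to $w'$.
\end{proofof}

The following description of the $\A$-redexes of a word will be used
repeatedly.
\begin{itemize}
\item[$(*)$] A \eqref{eq:C}-redex is a prefix of a digit $[d]$ with $d\geq4$.
  A \eqref{eq:T}-redex is a prefix of a sequence of consecutive digits
  $[1][3][2]^{N-1}[d]$ with $d\geq2$.
\end{itemize}
In particular, a redex can only begin at a digit that is $1$ or at least $4$,
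and all further digits that it meets are at least $2$.

\begin{proofof}{Lemma~\ref{lem:nf} (Normal Forms)}
(a) Rule \eqref{eq:C} decreases the length. Rule \eqref{eq:T} preserves the
length, as $|\alpha|=|\tb\tau|=14$. Its left-hand side begins with
$\ta\tb^5\ta$ and its right-hand side with $\ta\tb^6$. So both rules are
decreasing in the length-lexicographic order with $\ta>\tb$, and $\A$
terminates.

Two redexes can only overlap if they meet a common digit. By $(*)$, this is
impossible for two different \eqref{eq:C}-redexes and for two different
\eqref{eq:T}-redexes. A \eqref{eq:C}-redex can only overlap a
\eqref{eq:T}-redex in its last digit. So the only critical pair arises from
$\alpha H\tb^2=[1][3][2]^{N-1}[4]$. Its two reducts are
\[
  [1][3][2]^{N-1}\,\tb^4\qquad\text{and}\qquad[2]^{N-1}[3][0][3]\,\tb^2 .
\]
By Lemma~\ref{lem:carry}, both reduce to $\tb^{2N+6}$.

(b) As $z$ is proper, the digits of $\nf(x)\,z$ are those of $\nf(x)$ followed
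by those of $z$. Both factors are irreducible. So a redex would have to begin
in $\nf(x)$ and meet the first digit of $z$, which contradicts $(*)$. Thus,
$\nf(x)\,z$ is irreducible.
\end{proofof}

\begin{proofof}{Lemma~\ref{lem:cross} (Crossing a Block)}
From $[2]H=H[2]$ and $\alpha H\to_\A H\tb\tau$, we obtain
$f(u)H\to_\A^*Hg(u)$. Hence,
\[
  \alpha\alpha\,f(u)\,H\;\to_\A^*\;(H\tb\tau)\,\tb\;\tau g(u).
\]
The word $H\tb\tau$ is a product of non-negative digits, ends with $[3]$, and
has weight $2N+4$. So $(H\tb\tau)\,\tb\toC^*\tb^{2N+5}$ by
Lemma~\ref{lem:carry}.
\end{proofof}

\begin{proofof}{Lemma~\ref{lem:select} (Selection)}
(a) Let $s=s(u)$. The word $\alpha\alpha f(u)$ is a product of non-negative
digits, ends with $[3]$, and has weight $8+4\mu|u|=4s$. Since $j-4\geq1$,
Lemma~\ref{lem:carry} yields
\[
  S(u)\,\tb^j\;=\;\ta^s\,\alpha\alpha f(u)\,\tb^{j-4}
  \;\toC^*\;\ta^s\,\tb^{4(s-1)+j}\;\toC^*\;\ta\tb^j .
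\]

(b) By (a), we have
\begin{equation}\label{eq:skip}
  S(u)\,\tb^j\;\toC^*\;\tb^{j-4}\qquad\text{for all $u\in\Delta^+$ and $j\geq8$.}
\end{equation}
Now $L\,\tb^{8+4(r-k)}\toC P_r\,\tb^{4+4(r-k)}$, and $r-k$ applications of
\eqref{eq:skip} lead to $P_k\tb^4$. The argument for $M$ is the same.

(c) Let $s=s(u_k)$ and $j=2N+5-4s-4(k-1)$. The choice of $N$ ensures $j\geq9$.
We obtain
\begin{align*}
  P_k\tb^4H
  &=P_{k-1}\,\ta^s\,\alpha\alpha f(u_k)\,H\\
  &\to_\A^*P_{k-1}\,\ta^s\,\tb^{2N+5}\,\tau g(u_k)
     &&\text{by Lemma~\ref{lem:cross}}\\
  &\toC^*P_0\,\tb^j\,\tau g(u_k)
     &&\text{by \eqref{eq:C} and \eqref{eq:skip}}\\
  &=\alpha H\,\tb^{j-4}\,\tau g(u_k)\\
  &\toC^*\tb^{2N+j}\,\tau g(u_k)
     &&\text{by Lemma~\ref{lem:carry}.}
\end{align*}
Moreover, $2N+j=4N+9-4s-4k=K_k(u_k)$. The argument for $Q_k$ is the same, with
$v_k$ and $H\tb\tau$ in place of $u_k$ and $\alpha H$.
\end{proofof}

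\begin{proofof}{Lemma~\ref{lem:contexts} (Right Contexts)}
Call a word \emph{admissible} if it begins with $\ta$ or with $\tb^4$. Both
left-hand sides of $\A$ begin with $\ta$ and both right-hand sides are
admissible. Hence, $\A$-steps preserve admissibility.

We show by induction on $k\in\{0,\ldots,r\}$ that for every admissible
irreducible word $w$, one of (i)--(iii) holds with $P_kw$ and $Q_kw$ in place of
$Ly$ and $My$. The lemma is the case $k=r$ and $w=\nf(\ta y)$.

\smallskip\noindent
\emph{Case 1: $w$ begins with $\ta$.} The last digit of $P_0$ is $[-2]$, and the
last digit of $Q_0$ and of every $S(u)$ is $[-1]$. By $(*)$, the words $[-2]w$
and $[-1]w$ are irreducible. So (ii) holds with $z=w$.

\smallskip\noindent
In all other cases, we have $w=\tb^4w'$ for an irreducible word $w'$.

\smallskip\noindent
\emph{Case 2: $k=0$.} Then $P_0w=\alpha Hw'\to_\A H\tb\tau w'=Q_0w$, so (i)
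holds.

\smallskip\noindent
\emph{Case 3: $k\geq1$ and $w'$ begins with $\tb$.} Then $w$ begins with
$\tb^5$. By Lemma~\ref{lem:select}(a), we have $P_kw\approx P_{k-1}\,\ta w$ and
$Q_kw\approx Q_{k-1}\,\ta w$. So the claim follows from the induction
hypothesis for the admissible word $\nf(\ta w)$.

\smallskip\noindent
\emph{Case 4: $k\geq1$, $w'$ is proper, and $H$ is not a prefix of $w'$.} Both
$P_k\tb^4$ and $Q_k\tb^4$ end with $\alpha$, so both $P_kw$ and $Q_kw$ end with
$[1][3]\,w'$. By $(*)$, a redex of this suffix would have to begin at its first
digit, and then $H$ would be a prefix of $w'$. So the suffix is irreducible,
and (ii) holds with $d=d'=1$ and $z=[3]\,w'$.

\smallskip\noindent
\emph{Case 5: $k\geq1$ and $w'=Hz$.} Then $z$ is irreducible, and
Lemma~\ref{lem:select}(c) yields
\[
  P_kw\approx\tb^{K_k(u_k)}\,\tau g(u_k)\,z,\qquad
  Q_kw\approx\tb^{K_k(v_k)}\,\tau g(v_k)\,z .
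\]
If $z$ is proper, then this is (iii). Otherwise, let $z=\tb z'$. For
$u\in\{u_k,v_k\}$, the word $\tau g(u)$ is a product of non-negative digits
that ends with $[3]$, and $K_k(u)+\wt{\tau g(u)}=4(N-k)+4$ does not depend on
$u$. So by Lemma~\ref{lem:carry}, both words reduce to $\tb^{4(N-k)+5}z'$, and
(i) holds.
\end{proofof}

\begin{proofof}{Lemma~\ref{lem:inv} (Invariance)}
It suffices to consider a single application of an equation. The reading only
depends on the normal form, so it is not changed by $\ta\tb^8=\tb^4$. Thus, let
$w=xLy$ and $w'=xMy$. We distinguish the cases of Lemma~\ref{lem:contexts}.

In case (i), we have $\nf(w)=\nf(w')$.

In case (ii), Lemma~\ref{lem:nf}(b) gives $\nf(w)=\nf(xp)\,[d]\,z$ and
$\nf(w')=\nf(xp')\,[d']\,z$. A word of the form \eqref{eq:form} is proper and
only has the digits $[0]$, $[2]$, and $[3]$. Hence, every suffix of this form
lies within $z$, and $w$ and $w'$ have the same trace.

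In case (iii), let $x_1=\nf(x\,\tb^{K_k(u_k)})$ and
$x_2=\nf(x\,\tb^{K_k(v_k)})$. By $(*)$, the words $\tau g(u_k)\,z$ and
$\tau g(v_k)\,z$ are irreducible. Their first digit is $[0]$, so
Lemma~\ref{lem:nf}(b) gives
\[
  \nf(w)=x_1\,\tau g(u_k)\,z,\qquad\nf(w')=x_2\,\tau g(v_k)\,z .
\]
Both words end with $\tau z$. In a word of the form \eqref{eq:form}, each
suffix that begins at a digit $[0]$ has this form again. So if $\tau z$ is not
of the form \eqref{eq:form}, then every suffix of this form lies within $z$,
and the two traces are equal.

Now let $\tau z$ be of the form \eqref{eq:form} with the sequence $J$. Then the
traces of $w$ and $w'$ are
\[
  I_1\,\tr(u_k)\,J\qquad\text{and}\qquad I_2\,\tr(v_k)\,J,
\]
where $I_1$ and $I_2$ are the traces of $x_1\tau$ and $x_2\tau$. The two
readings proceed identically within $J$, and there are three possibilities.
\begin{itemize}
\item They stop within $J$, after removing $\tr(\lm)$ or at a pair of numbers
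  that belongs to no letter. Then $\rho(w)=\rho(w')$.
\item They continue until exactly one number of $J$ is left. The preceding
  number is the last one of $\tr(u_k)$ or $\tr(v_k)$, so it is greater than $m$
  and cannot be the first number of any $\tr(c)$. Both readings stop, and again
  $\rho(w)=\rho(w')$.
\item They remove all of $J$ and obtain a word $t'$ without $\lm$. Then they go
  on to remove $\tr(u_k)$ and $\tr(v_k)$, respectively. If $u_k=v_k$ is the
  equation $\lm=\lm\bl$, then both stop there. Otherwise, $u_k$ and $v_k$ do
  not contain $\lm$ and have the same length, so $x_1=x_2$ and $I_1=I_2$. In
  both situations, $\rho(w)=t\,u_k\,t'$ and $\rho(w')=t\,v_k\,t'$ for some
  word $t$.
\end{itemize}
Deleting $\bl$ and $\lm$ turns every padded equation into an equation of $E_0$
or into one with identical sides. Hence, $\rho_0(w)=_{E_0}\rho_0(w')$.
\end{proofof}

\begin{proofof}{Thm.~\ref{thm:sim} (Simulation by Two Equations)}
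\underline{If}: By Lemma~\ref{lem:nf}(b), $\nf(\enc u)$ ends with
$\tau g(\lm u)$. Thus, $\rho(\enc u)=\lm u$ and $\rho_0(\enc u)=u$, and likewise
for $v$. Now Lemma~\ref{lem:inv} applies.

\smallskip\noindent
\underline{Only if}: Lemma~\ref{lem:select}(b) for $k=0$ yields
\[
  \alpha H\;=\;P_0\tb^4\;=_E\;L\,\tb^{8+4r}\;=_E\;M\,\tb^{8+4r}
  \;=_E\;Q_0\tb^4\;=\;H\tb\tau .
\]
So every $\A$-step is an equality modulo $E$. For $1\leq k\leq r$,
Lemma~\ref{lem:select}(b) and (c) now give
\[
  \tb^{K_k(u_k)}\,\tau g(u_k)\;=_E\;\tb^{K_k(v_k)}\,\tau g(v_k).
\]
Let $4t+1$ be the smaller of the two exponents, where $t\geq1$ by the choice of
$N$. We multiply by $\ta^t\tb^3$ on the left and apply \eqref{eq:C} $t$ times
on each side. This results in
\begin{align}
  \tb^4\,\tau g(u_k)&\;=_E\;\tb^4\,\tau g(v_k)
     \qquad\text{if $|u_k|=|v_k|$,}\label{eq:bal}\\
  \tb^{4+4\mu}\,\tau g(\lm)&\;=_E\;\tb^4\,\tau g(\lm\bl).\label{eq:unbal}
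\end{align}
Let $w,w'\in(\Gamma\cup\{\bl\})^*$. Since $g(\lm w)$ ends with $\tb^4\tau$,
\eqref{eq:bal} implies $\enc{w\,u_k\,w'}=_E\enc{w\,v_k\,w'}$ whenever
$|u_k|=|v_k|$. Moreover, $\tb^4=_E\ta^\mu\tb^{4+4\mu}$ and \eqref{eq:unbal}
imply
\[
  \enc w\;=_E\;\ta^{\mu|w|}\,\ta^\mu\,\tb^{4+4\mu}\,\tau g(\lm w)
  \;=_E\;\ta^{\mu(|w|+1)}\,\tb^4\,\tau g(\lm\bl w)\;=\;\enc{\bl w}.
\]
So modulo $E$, we can create and delete blanks at the left end of an encoded
word, and we can move them to any position by the equations $c\bl=\bl c$. To
simulate a step with $E_0$, we insert the required blanks, apply the padded
equation, and delete the resulting blanks. Hence, $u=_{E_0}v$ implies
$\enc u=_E\enc v$.
\end{proofof}

\begin{proofof}{Thm.~\ref{thm:transfer} (Transfer of Termination)}
\underline{Only if}: Assume that $z_iv=_{E_0}z_{i+1}u$ for all $i\geq1$. Since
$|u|=|v|$ and $g(\lm z_i)$ ends with $\tau$, we have
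$\enc{z_iu}\,\$\to_\R\enc{z_iv}\,\$$. By Thm.~\ref{thm:sim}, we also have
$\enc{z_iv}\,\$=_E\enc{z_{i+1}u}\,\$$. So $\R/E$ is not SN.

\smallskip\noindent
\underline{If}: Consider a derivation with infinitely many $\R$-steps. No step
changes the number of $\$$'s. These letters divide each word into a fixed
number of factors over $\{\ta,\tb\}$, and each step changes just one factor.
Hence, infinitely many $\R$-steps act on the same factor. So there are words
$x_1,x_2,\ldots\in\{\ta,\tb\}^*$ with
\[
  x_i\,\tau g(v)\;=_E\;x_{i+1}\,\tau g(u)\qquad\text{for all $i\geq1$.}
\]
For every $x\in\{\ta,\tb\}^*$ and $w\in\Gamma^*$, Lemma~\ref{lem:nf}(b) shows
that the trace of $x\,\tau g(w)$ is the trace of $x\tau$ followed by $\tr(w)$.
Thus, $\rho_0(x\,\tau g(w))=\rho_0(x\tau)\,w$. With $z_i=\rho_0(x_i\tau)$,
Lemma~\ref{lem:inv} yields $z_iv=_{E_0}z_{i+1}u$ for all $i\geq1$.
\end{proofof}

\begin{proofof}{Thm.~\ref{thm:pi11} (One Rule Modulo Two Equations)}
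The problem is in $\Pi^1_1$, as it states that every infinite derivation has
only finitely many steps with $\ell\to r$.

For hardness, we use the following form of Kleene's normal form theorem
\cite{Rogers}. There is a uniformly decidable family of prefix-closed sets
$\mathcal T_e\subseteq\mathbb N^*$ such that
$\{e\in\mathbb N\mid\mathcal T_e\text{ has no infinite path}\}$ is
$\Pi^1_1$-complete. For $\sigma=(n_1,\ldots,n_k)\in\mathbb N^*$, let
\[
  \langle\sigma,e\rangle=1^{n_1}0\cdots1^{n_k}0\;0\,1^e\;\in\;\{0,1\}^* .
\]
This encoding is injective. Let $\pi$ be the partial computable function with
$\pi(\langle\sigma n,e\rangle)=\langle\sigma,e\rangle$ whenever $n\in\mathbb N$
and $\sigma n\in\mathcal T_e$, which is undefined on all other words.

We write a deterministic Turing machine for $\pi$ as an SRS $\D$ in the usual
way. Its alphabet $\Gamma$ consists of tape letters (including $0$ and $1$),
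states (including $X$, $Y$, and $q_0$), and end markers $\lend$ and $\rend$. A
\emph{configuration} is a word $\lend\,w\,q\,w'\,\rend$ with a state $q$ and
tape words $w,w'$. The machine starts at the right end of its input, and it
removes its blank cells before it halts at the right end of its output. So we
can arrange the following properties.
\begin{enumerate}[(D1),leftmargin=*]
\item Each side of a rule contains exactly one state. The marker $\lend$ can
  only be its first letter and $\rend$ only its last letter. Both sides of a
  rule contain the same markers.
\item Every configuration has at most one successor, and no left-hand side
  contains $Y$.
\item The state $X$ only occurs in the rules $0X\to X0$, $1X\to X1$, and
  $\lend X\to\lend q_0$.
\item For $w\in\{0,1\}^*$, the word $\lend\,w\,X\rend$ reduces to a
  configuration with the state $Y$ iff $\pi(w)$ is defined, and then this
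  configuration is $\lend\,\pi(w)\,Y\rend$.
\end{enumerate}
Let $E_0$ consist of the rules of $\D$, regarded as equations, and let $E$ be
as in Def.~\ref{def:E}. Neither set depends on $e$. Given $e$, we apply
Thm.~\ref{thm:transfer} to $u=01^eX\rend$ and $v=01^eY\rend$. The resulting rule
is computable from $e$. So it remains to show that $\mathcal T_e$ has an
infinite path iff there are words $z_1,z_2,\ldots\in\Gamma^*$ with
$z_iv=_{E_0}z_{i+1}u$ for all $i\geq1$.

\smallskip\noindent
\underline{Only if}: Let $\sigma_1,\sigma_2,\ldots$ be the nodes of an infinite
path, and define $z_i$ by $z_i\,01^e=\lend\,\langle\sigma_i,e\rangle$. By (D4),
we have $z_{i+1}u\to_\D^*z_iv$.

\smallskip\noindent
\underline{If}: Consider an $E_0$-derivation from $z_{i+1}u$ to $z_iv$. By (D1),
the order of the markers and states in a word never changes, if we disregard
the names of the states. The last state of the word changes from $X$ to $Y$. So
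by (D3), the equation $\lend X=\lend q_0$ is applied to it at some point. Hence,
every word of the derivation ends with a configuration. By (D1), each step takes
place either within this configuration or entirely to the left of it.

Therefore, each $z_i\,01^e$ ends with $\lend\,w_i$ for a unique tape word $w_i$,
and
\[
  \lend\,w_{i+1}\,X\rend\;=_{E_0}\;\lend\,w_i\,Y\rend
  \qquad\text{for all $i\geq1$.}
\]
Now we use the argument of Post \cite{Post}. The set of configurations is
closed under $E_0$-steps in both directions, and by (D2), $\to_\D$ is
deterministic and thus confluent on this set. As $\lend\,w_i\,Y\rend$ is
irreducible, we get $\lend\,w_{i+1}\,X\rend\to_\D^*\lend\,w_i\,Y\rend$. By (D3),
this implies $w_{i+1}\in\{0,1\}^*$, and by (D4), we have $\pi(w_{i+1})=w_i$.
Since every $w_i$ ends with $01^e$, it follows that
$w_i=\langle\sigma_i,e\rangle$, where $\sigma_{i+1}\in\mathcal T_e$ is a child of
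$\sigma_i$. So $\mathcal T_e$ has an infinite path.
\end{proofof}

\begin{proofof}{Cor.~\ref{cor:dp} (Loss of Minimality)}
(a) By Thm.~\ref{thm:egz} and \ref{thm:pi11}, such a function would reduce a
$\Pi^1_1$-complete set to a $\Pi^0_2$ set. But $\Pi^1_1$-complete sets are not
arithmetical.

(b) Reversing all words preserves relative termination. Let $\R$ consist of the
reversal of the rule constructed in the proof of Thm.~\ref{thm:pi11}, and let
$\R^=$ consist of both orientations of the two reversed equations. The only
defined letter of $\R$ is $\$$. It occurs exactly once in the right-hand side of
$\R$ and does not occur in $\R^=$. So $(\mathcal{DP}(\R),\R\cup\R^=)$ has one
pair and five rules, and by Thm.~\ref{thm:iborra} it is SN iff $\R/\R^=$ is SN.
This proves hardness, and membership in $\Pi^1_1$ follows from
Thm.~\ref{thm:egz}.
\end{proofof}

\end{document}
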